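\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathrm{E}\,}
\newcommand{\Var}{\mathrm{Var}\,}
\newcommand{\Cov}{\mathrm{Cov}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}.}
\begin{document}

\begin{center}{\bf On Universality and Convergence of Moments for Random Young Tableaux\\
and Longest Common Subsequences}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove Tracy--Widom limits, with convergence of all moments, in two problems for which no determinant formula is known. One concerns the first $k$ rows of the Young tableau of a random element of a conjugacy class with few cycles of lengths one and two. The other concerns the longest common subsequence of two random words of length $n$ on $q$ letters, when $n^{1/2+\delta}\le q=o(n^2)$. The same method shows that the Chv\'atal--Sankoff constants equal $2q^{-1/2}-2q^{-1}+O(q^{-3/2+\ep})$, and that the Tracy--Widom scaling of the variance fails for $q=n^a$ with $0<a<2/7$.
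\end{abstract}

Baik, Deift and Johansson \cite{BDJ} showed that the length of the longest increasing subsequence of a uniform permutation in $S_n$, suitably scaled, has in the limit the Tracy--Widom distribution $F_2$. This length is that of the first row $\lambda_1$ of the associated Young tableau. By \cite{O,BOO,J2} the vector
\begin{equation}\label{rows}
n^{-1/6}\,(\lambda_1-2\sqrt n,\ \dots,\ \lambda_k-2\sqrt n)
\end{equation}
converges in distribution to the $k$ largest points of the Airy point process. That all its moments converge was proved by Baik, Deift and Rains \cite{BDR}, and more simply by Widom \cite{W}, who also treated the growth model of \cite{GTW}. These results rest on exact formulas, although the limits are expected to hold much more widely. We shall confirm this in two cases.

In the first, the permutation is drawn from a conjugacy class. Kammoun \cite{K} obtained the limit law of (\ref{rows}) when the total number of cycles is $o(n^{1/6})$, and Dubach \cite{D} obtained first-order asymptotics for general classes. We find that cycles of length three or more need no restriction at all.

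\hd{Theorem 1} {\it Fix $k$ and $\delta>0$. Choose a permutation uniformly from a conjugacy class of $S_n$ with $c_1=o(n^{1/6})$ fixed points and $c_2\le n^{2/3-\delta}$ cycles of length two. Then (\ref{rows}) converges, in distribution and with all moments, to the $k$ largest points of the Airy point process.}\medskip

This applies, for example, to a product of $n/3$ disjoint 3-cycles.

The second problem is older. Let $X_1\cdots X_n$ and $Y_1\cdots Y_n$ be independent uniform words on $q$ letters, and let $L$ be the length of their longest common subsequence. Chv\'atal and Sankoff \cite{CS} showed that $\E L/n$ has a limit $\gamma_q$. Kiwi, Loebl and Matou\v sek \cite{KLM} proved the conjecture of Sankoff and Mainville that $\gamma_q\sqrt q\to2$.

If we mark the sites $(i,j)$ with $X_i=Y_j$, then $L$ is the length of the longest sequence of marks that increases strictly in both coordinates. Marking the sites independently with probability $1/q$ gives instead the Bernoulli matching model, whose corresponding length we call $L^*$. This is a solvable growth model closely related to that of \cite{GTW}. Its time constant is $2/(\sqrt q+1)$ \cite{Se} and its fluctuations are given by $F_2$ \cite{MN,PS,BG}. It has long been proposed as an approximation to $L$ for large alphabets \cite{BM,MN}. We justify the approximation on the scale of the fluctuations.

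\hd{Theorem 2} {\it Fix $\delta>0$ and let $n\to\infty$ with $n^{1/2+\delta}\le q=o(n^2)$. Then
\[\Big(L-\frac{2n}{\sqrt q+1}\Big)\Big/\Big(\frac n{\sqrt q}\Big)^{1/3}\]
converges to $F_2$ in distribution and with all moments.}

\hd{Theorem 3} {\it For every $\ep>0$ we have $\gamma_q=2q^{-1/2}-2q^{-1}+O(q^{-3/2+\ep})$ as $q\to\infty$.}\medskip

Theorem 2 gives $\Var L$ the order $n^{2/3}q^{-1/3}$. The next result shows that this is false for $n^\delta\le q\le n^{2/7-\delta}$, so some lower bound on $q$ is needed whatever the centering.

\hd{Theorem 4} {\it Fix $\delta,\ep>0$. If $n$ is large and $n^\delta\le q\le n$ then $\Var L\ge n^{1-\ep}q^{-3/2}$.}\medskip

We remove the dependence one piece at a time. This is Lindeberg's method, which was put in a general form by Chatterjee \cite{C} and applied to last passage percolation by Suidan \cite{Su}. The error in one step vanishes unless several dependent points all lie on nearly longest increasing sequences. The main work is to show that the set of such locations is very thin, in every intermediate model. No exact formula enters that argument.

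Let $\om$ be a finite set in the square $Q=[0,N]^2$. A {\it chain} is a sequence of points of $\om$ strictly increasing in both coordinates. A {\it $k$-family} consists of $k$ disjoint chains, and $G_k(\om)$ is the largest number of points in a $k$-family. For the graph of a permutation $G_k=\lambda_1+\dots+\lambda_k$, by Greene's theorem \cite{G}. We use two kinds of random sets.

In a {\it graph model} $N=\sqrt n$. We are given a directed graph with $n$ edges, no loops, at most $n^{2/3}$ cycles of length two, and all in- and out-degrees at most one. The vertices have independent labels $U_v$, uniform on $(0,N)$, and the edge $u\to v$ contributes the point $(U_u,U_v)$.

In a {\it word model} $\xi=q^{-1/2}$ and $N=n\xi$, and we assume $q\ge N^\delta$ with $\delta>0$ fixed. The site $(i,j)$, in column $i$ and row $j$, is placed at $((i-\frac12)\xi,(j-\frac12)\xi)$. An arbitrary nonrandom set of sites is declared {\it free}. Each free site belongs to $\om$ according to its own independent coin, with probability $1/q$. Any other site belongs to $\om$ when $X_i=Y_j$.

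We say that an event holds {\it with overwhelming probability} if it fails with probability $O(N^{-D})$ for every $D$, uniformly over these models. Throughout, $N$ is large.

Adjoin $(0,0)$ and $(N,N)$ to a chain. The closed rectangles spanned by consecutive points are its {\it gaps}. With $k$ fixed, let $\Gamma_b(\om)$ be the union of the gaps of all chains in all $k'$-families, $k'\le k$, that have at least $G_{k'}(\om)-b$ points.

Suppose that $\om\subset\om'$ and that no $k$-family in $\om'$ has more than $c$ points outside $\om$. Then
\begin{equation}\label{mono}
\Gamma_b(\om)\subset\Gamma_{b+c}(\om'),\qquad \Gamma_b(\om')\subset\Gamma_{b+c}(\om),
\end{equation}
\begin{equation}\label{only}
G_{k'}(\om')=G_{k'}\big(\om\cup(\om'\cap\Gamma_c(\om))\big)\qquad(k'\le k).
\end{equation}
Indeed, deleting from a family its points outside $\om$ loses at most $c$ points and enlarges the gaps, and the deleted points lie in the new gaps.

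The estimate on which everything depends is the following.

\hd{Proposition 1} {\it Fix $k$, $b$ and $\ep>0$. With overwhelming probability the intersection of $\Gamma_b(\om)$ with each horizontal or vertical line can be covered by $N^\ep$ unit intervals.}\medskip

For the proof put $m=\lceil N^\alpha\rceil$, where $\alpha>0$ is small enough in terms of $k,b,\delta,\ep$. Call a rectangle in $Q$, open or closed, {\it moderate} if its sides are at least $m$ and the ratio of the longer to the shorter is at most $m$. Its area is written $|R|$.

\hd{Lemma 1} {\it Fix $r$ and $\eta>0$. With overwhelming probability the following hold.

(a) $\big|G_r(\om\cap R)-2r|R|^{1/2}\big|\le\eta|R|^{1/2}$ for every moderate $R$.

(b) Every chain of at least $m$ points in a square of side $m^3$ has two consecutive points that differ by at least $m^{-10}$ in both coordinates.}

\hd{Proof} We use two standard results. Suppose that each of the indicators $I_a$ is independent of the collection of those outside a neighborhood $B_a\ni a$. By \cite[Theorem 2]{AGG} the total variation distance from $(I_a)$ to independent Poisson variables with the same means is at most a constant times
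\begin{equation}\label{stein}
\sum_a\sum_{a'\in B_a}\E I_a\,\E I_{a'}+\sum_a\sum_{a'\in B_a\setminus\{a\}}\E I_aI_{a'}.
\end{equation}
Next let $V\ge0$ be an integer-valued function of independent variables. Suppose that changing one variable changes $V$ by $O(1)$, and that whenever $V\ge y$ there are $O(y)$ variables whose values force this. Talagrand's inequality \cite{T} (see \cite[Section 7.7]{AS}) gives
\begin{equation}\label{tal}
\Pr(V\le x)\Pr(V\ge y)\le e^{-c(y-x)^2/y}\qquad(0\le x<y).
\end{equation}

First let $R$ have sides between $m^{1/2}$ and $2m^3$. In a graph model take the indicators that a given edge has its point in a given cell of a partition of $R$, with neighborhoods formed by edges that share a vertex. Then (\ref{stein}) is $O(m^{12}/N+m^6N^{-2/3})$, however fine the partition. So $\om\cap R$ agrees with a Poisson process of unit intensity with probability $1-o(1)$.

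In a word model take the indicators of the sites, with neighborhoods formed by rows and columns. They are pairwise independent, so (\ref{stein}) is $O(m^9\xi)$, and so is the probability that two points of $\om\cap R$ share a row or column. Moving each point to a uniform position in its $\xi\times\xi$ cell, we reach the same conclusion without changing the chains.

It follows from the limit theorem for (\ref{rows}) that $G_r(\om\cap R)/|R|^{1/2}\to2r$ in probability, uniformly. Each label, letter or coin affects at most two points of a chain, and each point is certified by at most two variables. So (\ref{tal}) gives the estimate (a) for this $R$, with overwhelming probability and for any fixed $\eta$. We apply this to the polynomially many rectangles with corners in a grid of mesh about one. By monotonicity, the estimate then holds at once for all rectangles with sides between $2m^{1/2}$ and $m^3$.

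Now let $R$ be moderate, with sides $w\le h$, and put $T=\lfloor w/m\rfloor$. Concatenating families in $T$ similar rectangles along the diagonal gives the lower bound. For the upper bound cut a chain into $2T$ pieces by the lines $x/w+y/h=i/T$, with coordinates measured from the lower left corner. Each piece lies in a rectangle with sides $(u+\eta)w/T$ and $(v+\eta)h/T$, where $u,v\ge0$ and $u+v\le1$. It therefore has at most $(1+O(\eta))|R|^{1/2}/T$ points. Since $G_r\le rG_1$ and $\eta$ is arbitrary, (a) follows.

For (b) call two points aligned if they differ by less than $m^{-10}$ in some coordinate. In a square of side $2m^3$ let $V$ be the largest $l$ for which there is a chain $z_1,z_1',\dots,z_l,z_l'$ with each pair $z_i,z_i'$ aligned. In a Poisson process the expected number of pairs differing by less than $2m^{-10}$ in some coordinate is $O(1/m)$, so $\Pr(V=0)\to1$. By (\ref{tal}), $\Pr(V\ge m/3)\le 2e^{-cm}$. A union bound over a grid of squares finishes the proof.\medskip

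It suffices to prove Proposition 1 for families with exactly $k$ chains. We call such a family {\it nearly optimal} if it has at least $G_k(\om)-b$ points. Let $\Sigma$ be the part of $Q$ where $|x-y|\le N/100$. The next proof is a halving argument of the kind familiar from the study of geodesics.

\hd{Lemma 2} {\it With overwhelming probability every chain of every nearly optimal family has all its gaps in $\Sigma$. With the corners adjoined, it can be cut into consecutive stretches, each having between $m^2$ and $3m^2$ steps, and width and height between $m$ and $m^3$.}

\hd{Proof} Take $\eta$ small in terms of $\alpha$, and assume Lemma 1(a) for one chain and for $r\ge(3k+1)/\eta$ chains. If a stretch of $l$ steps spans a moderate rectangle $R$, then
\begin{equation}\label{len}
l=(2+O(\eta))\,|R|^{1/2}.
\end{equation}
The upper bound is immediate. For the lower bound, the interior of $R$ contains $r$ disjoint chains with at least $(2r-\eta)|R|^{1/2}$ points in all. The other chains of our family use at most $3k|R|^{1/2}$ of these. So one of the $r$ chains has at least $(2-\eta)|R|^{1/2}$ points that they do not use. These points may replace the interior of the stretch, and the gain is at most $b$. This proves (\ref{len}).

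Suppose that a stretch has $l\ge3m^2$ steps, width $w$ and height $h$, and that $w/l$ and $h/l$ lie in $[m^{-1/4},m^{1/4}]$. Cut it at its middle index, and let the first half have width $uw$ and height $vh$. This half lies in a moderate rectangle with sides $\max(u,\eta)w$ and $\max(v,\eta)h$. Lemma 1(a) and (\ref{len}) give $uv\ge\frac14-O(\eta)$. Similarly $(1-u)(1-v)\ge\frac14-O(\eta)$. Multiplying, we find that $u$ and $v$ are $\frac12+O(\sqrt\eta)$. Thus passing to either half multiplies $w/l$ and $h/l$ by $1+O(\sqrt\eta)$.

For the whole chain these ratios are close to $\frac12$, by (\ref{len}). There are at most $\log_2 3N$ successive halvings, so the ratios change in all by a factor $N^{O(\sqrt\eta)}$ and stay in the required interval. We may therefore continue until $l<3m^2$, which gives the stretches. After eight halvings the points of division are within $O(\sqrt\eta N)$ of the points $(iN/256,iN/256)$, so all gaps lie in $\Sigma$.\medskip

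Divide the plane into half-open squares of side $m^{-13}$, and call a horizontal row of them a {\it band}. A square in the band $B$ is {\it available} if it lies in $\Sigma$ and in the interior of a gap of a nearly optimal family whose points are all in $\Sigma\setminus B$. There cannot be many of these, for otherwise one of them would contain enough points to beat the optimum.

\hd{Lemma 3} {\it Put $r=2b+1$ and $S=m^{27r}$. With overwhelming probability each band has fewer than $S$ available squares.}

\hd{Proof} Fix $B$ and cut it into $r$ strips of height $t=m^{-13}/r$. Each square of $B$ has $r$ subsquares of side $t$ along its diagonal, one in each strip. We shall construct a $\sigma$-field $\mathcal F$ with the following properties.

(i) The set $\om^0=\om\cap(\Sigma\setminus B)$ is $\mathcal F$-measurable.

(ii) On an $\mathcal F$-measurable event of overwhelming probability, each strip has some number $M\ge1$ of {\it trials}, which produce points of $\om$. Given $\mathcal F$, all trials of all strips are independent. For any $s\le S$ subsquares of a strip that lie in $\Sigma$, each of its trials puts a point in their union with conditional probability at least $cst^2/M$.

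Grant this for the moment. Let $\mathcal O$ be the set of squares of $B$ that lie in $\Sigma$ and in the interior of a gap of a $k$-family of $\om^0$ with at least $G_k(\om^0)-b$ points. It is $\mathcal F$-measurable and contains every available square. If there is an available square then $G_k(\om)\le G_k(\om^0)+b$. If a square of $\mathcal O$ contains a chain of $r$ points of $\om$ then $G_k(\om)\ge G_k(\om^0)+b+1$. So it is enough to show that, among any $S$ squares of $B\cap\Sigma$ chosen $\mathcal F$-measurably, with overwhelming probability one has a point in each of its diagonal subsquares.

Take $s$ subsquares in one strip, with $m^{27}\le s\le S$, and perform its trials in order. Until half of the subsquares have been hit, each trial hits a new one with probability at least $cst^2/2M$. By comparison with a binomial variable, at least $cst^2/4\ge sm^{-27}$ are hit, except with probability $e^{-c'm}$. We apply this to the $r$ strips in turn, each time keeping only squares that have been hit in all earlier strips. At least one square remains.

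We now construct $\mathcal F$. In a word model it is generated by the word $X$ and by the letters and coins of the rows outside $B$. The trials are the rows, so $M$ is of order $t\sqrt q$. Consider the columns over two unit intervals with integer endpoints. The number of them that repeat an earlier letter among these columns is dominated by a binomial variable with bounded mean. Hence, with overwhelming probability,
\begin{equation}\label{rep}
\text{over any two such intervals at most $m$ pairs of columns have equal letters.}
\end{equation}
The number $I$ of columns through $s$ subsquares is of order $st\sqrt q$. By Bonferroni's inequality and (\ref{rep}), a given row has a point in one of them with probability at least
\[\frac Iq-\frac{I^2}{q^2}-\frac{4S^2m}q\ \ge\ \frac I{2q},\]
since $\alpha$ is small. This gives (ii), and (i) is clear.

In a graph model choose at least $n/4$ pairwise nonadjacent vertices, each having an outgoing edge and none on a cycle of length two. This is possible because the graph is a union of paths and cycles. For a chosen vertex $v$ let $y_v$ be the label of its successor and $x_v$ that of its predecessor. We call $v$ a trial of a given strip if the height $y_v$ lies in the strip and
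\[|U_v-y_v|\le N/10,\qquad |x_v-y_v|\ge N/4.\]
The last condition is dropped when $v$ has no predecessor. Let $\mathcal F$ be generated by the set of trials and the labels of all other vertices.

The points that depend on a trial are $(U_v,y_v)$, which is in $B$, and $(x_v,U_v)$, which is outside $\Sigma$. This gives (i). Given $\mathcal F$, the labels of the trials are independent and uniform on the intervals $|x-y_v|\le N/10$, $0<x<N$. So each trial hits one of $s$ given subsquares in $\Sigma$ with probability at least $st/N$. Finally, a chosen vertex is a trial of the strip with probability at least $t/20N$, and these events can be split into three classes of independent events. Thus $M\ge cNt$ with overwhelming probability, and (ii) follows.

\hd{Proof of Proposition 1} Assume the conclusions of Lemmas 1--3, and let $z$ lie in a gap of a nearly optimal family. By Lemma 1(b) the stretch containing this gap also has a gap with both sides at least $m^{-10}$. Within that gap take a range of heights of length $m^{-10}$. It contains at least $m^3-3$ bands in its interior. By Lemma 2 the family has at most $k(6m^2+1)$ points at these heights, so one of the bands contains none of them. Hence there is an available square within $m^3$ of $z$ in each coordinate.

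By Lemma 3 there are $O(m^{16}S)$ available squares within $m^3$ of a horizontal line. So the possible $z$ on this line are covered by $O(m^{19}S)$ unit intervals, which is $o(N^\ep)$ for small $\alpha$. Both classes of models are preserved when the coordinates are interchanged, so the same is true of vertical lines.\medskip

We turn to the replacement argument. Write $G=(G_1,\dots,G_k)$, fix $\mu\in\mathbb R^k$ and put $Z=1+|G-\mu|$. Our test functions are $f=Z^p$, with $p$ a positive integer, and $f=\phi(G)$ with $\phi$ of Lipschitz constant one, in which case we set $p=1$. A bounded change in $G$ changes $Z$ by a bounded factor and $f$ by $O(Z^{p-1})$.

A step from one model to another {\it costs} $e$ if it changes each $\E f$ by $O(e\|Z\|_p^{p-1})$. Since $|x^p-y^p|\ge|x-y|y^{p-1}$ for $x,y>0$, such a step changes $\|Z\|_p$ by $O(e)$. We say that two models are {\it within} $e$ if they are joined by steps of total cost $O(e)$. Their values of $\E\phi(G)$, and of each $\|Z\|_p$, then differ by $O(e)$. In particular, if $e=o(N^{1/3})$ then convergence of $(G-\mu)/N^{1/3}$, in distribution and with all moments, passes from one to the other.

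\hd{Proposition 2} {\it For every $\ep>0$, a uniform element of a conjugacy class with $c_2\le n^{2/3}$ is within $c_1+n^\ep(1+c_2/\sqrt n)$ of a uniform permutation.}

\hd{Proof} We use the construction of \cite{D}. Take $\tau$ in the class and the graph with edges $i\to\tau(i)$. If $\rho(i)$ is the rank of $U_i$, the points $(U_i,U_{\tau(i)})$ have the pattern $\rho\tau\rho^{-1}$, which is uniform in the class.

To {\it split} a vertex $v$ of degree two is to give its outgoing edge a new tail $v'$ with an independent label. After all $n$ vertices have been split the points are independent, and their pattern is a uniform permutation. We split the loops first, at cost one each. From then on we have graph models.

Let the edges at $v$ be $u\to v\to w$. Put $P=(U_u,U_v)$, $R=(U_v,U_w)$ and $R'=(U_{v'},U_w)$, and let $\om_0$ consist of the points of the other edges. Define
\[\Delta(P,R)=f(\om_0\cup\{P,R\})-f(\om_0\cup\{P\})-f(\om_0\cup\{R\})+f(\om_0).\]
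Since $\om_0\cup\{R\}$ and $\om_0\cup\{R'\}$ have the same law, splitting $v$ changes $\E f$ by $\E\Delta(P,R')-\E\Delta(P,R)$.

Let $\om^-$ be $\om$ without the points, at most four, that involve $u$, $v$ or $w$. We have $\Delta(P,R)=O(Z(\om^-)^{p-1})$, and by (\ref{only}) it vanishes unless both $P$ and $R$ lie in $\Gamma_4(\om^-)$. By (\ref{mono}) and Proposition 1, with overwhelming probability all horizontal and vertical sections of this set have length at most $N^\ep$. The labels $U_u,U_v,U_w$ are independent of $\om^-$.

If $u\ne w$, condition on such an $\om^-$ and on $U_v$. Both points then lie in $\Gamma_4(\om^-)$ with probability at most $N^{2\ep-2}$. If $u=w$ we use only $P$, and get $N^{\ep-1}$. The same bounds hold with $R'$, and the exceptional event is negligible by H\"older's inequality. The case $u=w$ occurs once for each cycle of length two. Adding the costs proves the proposition.\medskip

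Theorem 1 follows, with $\mu_i=2i\sqrt n$, from the results quoted for (\ref{rows}).

For the words we take $k=1$. Here there is more cancellation, because the marks are pairwise independent.

\hd{Proposition 3} {\it If $q\ge N^\delta$ then $L$ is within $N^{1+\ep}/q$ of $L^*$, for every $\ep>0$.}

\hd{Proof} We make the sites free one at a time, row after row. Let $\om$ be the configuration just before row $j$ is begun, and consider the step at $(i,j)$. Fix all variables except $X_i$ and $Y_j$. Let $D(x,y)$ be the value of $f$ with $(i,j)$ present minus its value with $(i,j)$ absent, when $X_i=x$ and $Y_j=y$. The step decreases $\E f$ by
\begin{equation}\label{step}
\E\big[(1_{X_i=Y_j}-q^{-1})\,D(X_i,Y_j)\big]
=\frac1{2q}\,\E\big[D(x,x)+D(y,y)-D(x,y)-D(y,x)\big],
\end{equation}
where $x$ and $y$ are new independent uniform letters.

Let $\om^-$ be $\om$ without column $i$ and row $j$. By (\ref{only}), the only sites of this column and row that matter are those in $\Gamma_2(\om^-)$. So $D=0$ unless $(i,j)$ lies in this set. Also $D(x,\cdot)=D(y,\cdot)$ unless the set contains a site $(i,j')$ with $j'\ne j$ and $Y_{j'}\in\{x,y\}$. There is a similar statement for the second argument. The bracket on the right of (\ref{step}) therefore vanishes unless there are $i'\ne i$ and $j'\ne j$ with
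\begin{equation}\label{three}
(i,j),\ (i',j),\ (i,j')\in\Gamma_2(\om^-)
\end{equation}
and $X_{i'},Y_{j'}\in\{x,y\}$. Averaged over $x$ and $y$, the last condition has probability at most $2q^{-1}1_{X_{i'}=Y_{j'}}+2q^{-2}$.

Remove column $i'$ and row $j'$ as well, and call the result $\om^=$. It is independent of $X_{i'}$ and $Y_{j'}$. The bracket is $O(Z(\om^=)^{p-1})$, and by (\ref{mono})
\[\Gamma_2(\om^-)\subset\Gamma_4(\om^=)\subset\Gamma_8(\om).\]
We first enlarge the set in (\ref{three}) to $\Gamma_4(\om^=)$, which allows us to replace $1_{X_{i'}=Y_{j'}}$ by its mean $1/q$. We then enlarge it to $\Gamma_8(\om)$. Summing over $i,i',j'$, we find that the whole of row $j$ changes $\E f$ by
\[O\big(q^{-3}\,\E[Z(\om)^{p-1}T_j]\big),\]
where $T_j$ counts the triples $(i,i',j')$ for which the three sites lie in $\Gamma_8(\om)$.

We always have $T_j\le(N\sqrt q)^3$, and by Proposition 1 we have $T_j\le(2N^{\ep/3}\sqrt q)^3$ with overwhelming probability. So by H\"older's inequality a row costs $N^\ep q^{-3/2}$. There are $N\sqrt q$ rows, and the proposition follows.\medskip

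We need the asymptotics of $L^*$ when $q$ varies with $n$. The argument is the usual one, with the lower tail obtained from the trace as in \cite{W}.

\hd{Lemma 4} {\it Put $\mu=2n/(\sqrt q+1)$. If $q\to\infty$ and $N\to\infty$ then $(L^*-\mu)/N^{1/3}$ converges to $F_2$ in distribution and with all moments.}

\hd{Proof} We recall the reduction to geometric weights \cite{PS,BG}. Extend the independent marks to the quadrant, and let $L^*(i,j)$ be the length for the $i\times j$ rectangle. The quantity $L^*(i+h,j+h)-h$ is nonincreasing in $h\ge0$. Let $H(i,j)$ be the first $h$ at which it is at most zero. Then $H(i,j)$ equals $h_1=\max(H(i-1,j),H(i,j-1))$ plus the length of the diagonal run of marks starting at $(i+h_1,j+h_1)$. These runs examine distinct sites. So $H$ is the last passage time for independent weights taking the value $l\ge0$ with probability $(1-\xi^2)\xi^{2l}$.

With $\nu=n-h$, the formulas of \cite{J1,BO} now give
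\[\Pr(L^*\le h)=\Pr(H(\nu,\nu)\le h)=\det(I-K_h).\]
Here $K_h$ acts on $\ell^2(h,h+1,\dots)$ with entries $\sum_{l\ge1}a_{i+l}a_{j+l}$, and the $a_j$ are the Fourier coefficients of
\[a(z)=\Big(\frac{1-\xi/z}{1-\xi z}\Big)^\nu,\qquad \log a(e^\zeta)=2\nu\sum_{l\ge1}\frac{\xi^l}l\sinh l\zeta.\]
The $a_j$ are real and $|a|=1$ on the unit circle, so $0\le K_h\le I$. Hence
\begin{equation}\label{trace}
1-\tr K_h\le\det(I-K_h)\le e^{-\tr K_h},\qquad \tr K_h=\sum_{l\ge1}l\,a_{h+l}^2.
\end{equation}

Since $\Pr(L^*\ge h)\le\binom nh^2q^{-h}\le(eN/h)^{2h}$, we need only consider $0\le h\le10N$. Then $M=\nu\xi$ is asymptotic to $N$. Put $h_0=2M/(1-\xi)$ and $h=h_0+sM^{1/3}$, and note that $h-h_0=(h-\mu)(1+\xi)/(1-\xi)$.

On the contour $\zeta=M^{-1/3}+i\theta$, $|\theta|\le\pi$, the real part of $\log a(e^\zeta)-h_0\zeta$ is at most $C-cM^{2/3}\theta^2$. For $\zeta=uM^{-1/3}$ with $u$ fixed, this function tends to $u^3/3$. Writing $j=h_0+xM^{1/3}$, we obtain
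\[|M^{1/3}a_j|\le Ce^{-x},\qquad M^{1/3}a_j\to\mathrm{Ai}(x),\]
the limit being locally uniform. For bounded $s$ the rescaled Hankel factors of $K_h$ therefore converge in Hilbert--Schmidt norm to those of the Airy kernel, and $\det(I-K_h)=F_2(s)+o(1)$. Also $\tr K_h\le Ce^{-2s}$, which bounds the upper tail.

Now let $-s$ be large, and put $w=\lfloor(h_0-h)/2\rfloor$ and $j_0=\lceil h_0\rceil$. The function $e^{-ij_0\theta}a(e^{i\theta})$ has modulus one, and its derivative has modulus at most $1+CM\theta^2$. The Fej\'er kernel of order $w$ has nine tenths of its mass within $A/w$ of zero, for an absolute constant $A$. Put $\theta_0=c(w/M)^{1/2}$ with $c$ small. For $-s$ large we have $A/w\le\theta_0$, so the Fej\'er mean of our function has modulus at least $\frac12$ for $|\theta|\le\theta_0$. Parseval's identity gives $\sum_{|j-j_0|<w}a_j^2\ge\theta_0/4\pi$. These $j$ satisfy $j-h\ge w$, and so $\tr K_h\ge c'|s|^{3/2}$. By (\ref{trace}) this bounds the lower tail, and the moments converge.

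\hd{Proof of Theorem 2} We have $N\to\infty$ and $N\le n^{3/4}$, so $q\ge N^{2/3+\delta}$. For $\ep<\delta$ the bound in Proposition 3 is $o(N^{1/3})$. Now apply Lemma 4.

\hd{Proof of Theorem 3} Alexander \cite{A} proved that $0\le\gamma_qn-\E L\le C(n\log n)^{1/2}$, with $C$ independent of the alphabet. Take $n=q^3$, so that $N=q^{5/2}$. By Proposition 3 and Lemma 4,
\[\gamma_q=\frac2{\sqrt q+1}+O\Big(\frac{N^{1/3}}n+\frac{N^{1+\ep}}{qn}+\Big(\frac{\log n}n\Big)^{1/2}\Big)=\frac2{\sqrt q+1}+O(q^{-3/2+3\ep}).\]
Expanding the first term gives the result.

\hd{Proof of Theorem 4} We use the word model with no free sites, and take $\ep$ small and $m^{32}\le N^\ep$. Let $W$ count the pairs with $0<i'-i\le\sqrt q$ and $X_i=X_{i'}$. It is a sum of at most $Nq$ pairwise independent indicators of mean $1/q$, so $\Var W\le N$. We estimate its covariance with $L$.

Fix $i<i'$, and let $\om^-$ be $\om$ without these two columns. Let $\Delta(x,y)$ be the second difference of $G_1$ when they are added to $\om^-$ with letters $x$ and $y$. Then $|\Delta|\le1$, and for independent uniform $x,y$
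\[\Cov(L,1_{X_i=X_{i'}})=q^{-1}\,\E[\Delta(x,x)-\Delta(x,y)].\]
Let $J$ be the set of rows $j$ for which $(i,j)$ or $(i',j)$ lies in $\Gamma_2(\om^-)$. By (\ref{only}) no other rows affect $\Delta$. We apply Proposition 1, (\ref{mono}), and (\ref{rep}) for the word $Y$. With overwhelming probability $|J|=O(N^\ep\sqrt q)$, and only $O(N^{3\ep})$ rows of $J$ share their letter with another row of $J$.

Since $\Delta(x,y)=0$ unless both letters occur in $J$, we have $\E\Delta(x,y)=O(N^{2\ep}/q)$. Suppose that $x$ occurs in exactly one row $j$ of $J$. A chain cannot use both $(i,j)$ and $(i',j)$, so $\Delta(x,x)\le0$. Moreover $\Delta(x,x)=-1$ if both sites are interior to one gap of a longest chain of $\om$, since that chain is also longest in $\om^-$. Let $\beta(i,i')$ count the rows for which the two sites have this property. Then
\[\Cov(L,1_{X_i=X_{i'}})\le-q^{-2}\big(\E\beta(i,i')-O(N^{3\ep})\big).\]

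By Lemmas 1 and 2, with overwhelming probability a longest chain has at least $N/3m^2$ gaps with both sides at least $m^{-10}$. The sum of $\beta(i,i')$ over our pairs is then at least $cNm^{-32}q^{3/2}$. Thus
\[-\Cov(L,W)\ge cN^{1-\ep}q^{-1/2}-O(N^{1+3\ep}/q)\ge c'N^{1-\ep}q^{-1/2}.\]
The Cauchy--Schwarz inequality gives $\Var L\ge c''N^{1-2\ep}/q$. Since $N/q=nq^{-3/2}$ and $\ep$ is arbitrary, the theorem follows.

\hd{Remark 1} Some hypothesis on short cycles is needed in Theorem 1. Involutions have different limit laws \cite{BR}, and a multiple of $\sqrt n$ points on the diagonal changes even the leading term \cite{BSS}. We do not expect the exponents $1/6$ and $2/3$ to be sharp.

\hd{Remark 2} We have not determined the limit law of $L$ for $q\le\sqrt n$, and in particular not for a fixed alphabet. The value $q=\sqrt n$ is where a difference of order $q^{-3/2}$ between $\gamma_q$ and $2/(\sqrt q+1)$ would show on the scale of the fluctuations. Below it the explicit centering in Theorem 2 should fail, although we have not proved this. Theorem 4 suggests how far the limit law itself survives.

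\hd{Conjecture} With $\gamma_qn$ in place of $2n/(\sqrt q+1)$, Theorem 2 holds for $n^{2/7+\delta}\le q=o(n^2)$.

\end{document}
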